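\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\swapnumbers
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\B}{\mathbf{B}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\QQ}{\mathcal{Q}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\EE}{\mathsf{E}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Glo}{\mathrm{Glo}}
\newcommand{\Ab}{\mathrm{Ab}}
\newcommand{\Tor}{\mathrm{Tor}}
\newcommand{\Span}{\mathrm{Span}}
\newcommand{\CAlg}{\mathrm{CAlg}}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\QCoh}{\mathrm{QCoh}}
\newcommand{\Map}{\mathrm{Map}}
\newcommand{\Hom}{\mathrm{Hom}}
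\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\res}{\operatorname{res}}
\newcommand{\TMF}{\mathrm{TMF}}
\newcommand{\mm}{/\!/}
\newcommand{\Comment}{\vspace{3mm}\noindent{\bf Comment:} }

\title[Norms on equivariant elliptic cohomology]{Norms on equivariant elliptic cohomology: Ultra-commutativity of TMF, and an obstruction for Barsotti-Tate groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that globally equivariant $\TMF$ has a unique coherent system of multiplicative norms. In particular, it is an ultra-commutative global ring spectrum for finite groups, and the $\Z/p^r$-equivariant elliptic formal group law is realized by a strictly commutative ring spectrum. Global Barsotti-Tate cohomology has no such norms when the \'etale part is constant of height at least $9$.
\end{abstract}

\maketitle

\section{Introduction}

A ring spectrum $R$ which is equivariant for a finite group $G$ can be commutative in three senses. It can be commutative up to homotopy. It can be an $E_\infty$-algebra in the $\infty$-category of genuine $G$-spectra. Finally, it can have a strictly commutative model. The last condition is much the strongest, because it supplies coherent norm maps $N_H^G\res^G_HR\to R$. These are the operations used by Greenlees and May \cite{gmay} and by Hill, Hopkins and Ravenel \cite{hhr}. A theory with this structure for all groups at once, compatibly with all homomorphisms, is called {\em ultra-commutative} \cite{schwede}. Equivariant K-theory and cobordism are examples, thanks to their geometric models. No such model is known for elliptic cohomology.

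\vspace{3mm}
Hu, Kriz and Somberg \cite[Theorem 8]{hks} realized two kinds of $\Z/p^r$-equivariant formal group laws by complex-oriented spectra. For the Weierstrass curve over $\Z[1/6][g_2,g_3,\Delta^{-1}]$ and $p>3$, they obtained a ring spectrum commutative in the first sense. For the universal deformation of a one-dimensional $p$-divisible group, they obtained an $E_\infty$-ring, called Barsotti-Tate cohomology. Norms are not constructed there.

\vspace{3mm}
The first two kinds of commutativity are by now well understood. Li \cite{li} proved an equivariant Landweber exact functor theorem. Lurie \cite{ell3} constructed tempered cohomology, and Gepner and Meier \cite{gm} constructed equivariant $\TMF$. Gepner, Linskens and Pol \cite{glp} made both into $E_\infty$-algebras in global spectra, and Linskens, Meier and Neugebauer \cite{lmn} classified such algebras for abelian groups.

The third kind has remained open for elliptic cohomology. Balderrama, Davies and Linskens \cite{bdl} record the conjecture that equivariant $\TMF$ is a global ultra-commutative ring. They work with finite groups, and announce a proof for the rationalization of $\TMF$.

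\vspace{3mm}
In this paper we prove that conjecture, integrally and for all finite groups. More precisely, {\em the global $E_\infty$-ring $\TMF$ has coherent norms along all finite index inclusions of compact Lie groups, and the space of such structures is contractible} (Theorem \ref{tmain}). On geometric fixed points, the norm divides an elliptic curve by a finite subgroup. After inverting $6$, we obtain a strictly commutative ring spectrum with the coefficients and the equivariant formal group law considered in \cite{hks} (Corollary \ref{chks}).

One might expect the same for Barsotti-Tate cohomology, but there is an obstruction. If the \'etale part is $(\Q_p/\Z_p)^m$, global norms produce a subgroup of $GL_m(\Q_p)$ which is simply transitive on lattices. For $m\geq 9$ there is no such subgroup (Theorem \ref{tbt}).

\vspace{3mm}
We do not construct any higher homotopies directly. We show that the space of {\em all} ring maps $N_H^G\TMF_H\to \TMF_G$ is contractible, provided the maps are required to be natural in groups mapping to $G$, including groups of positive dimension. Coherence is then formal. Contractibility is proved by isotropy separation, with the target replaced by an arbitrary $\TMF_G$-algebra. Because elliptic curves are proper, the mapping space takes limits of such algebras to limits. This leaves the case of an algebra concentrated on geometric fixed points, where the circle group detects an isogeny. Tate spectra are algebras of this kind, so they need no separate analysis.

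\vspace{3mm}
Several of the ideas have antecedents. The relation between power operations and isogenies goes back to Ando \cite{ando} and Ando, Hopkins and Strickland \cite{ahs}. Isogenies of oriented elliptic curves are studied by Grossman-Naples \cite{gn}, and their use for norms on geometric fixed points is announced in \cite{bdl}. The rigidity of global rings is a theme of \cite{lmn}, where the endomorphism spaces of global $KU$ and $KO$ are shown to be discrete. Our Section \ref{srig} is close to that work. The passage from coherent norms to strict commutativity is a theorem of Lenz, Linskens and P\"utzst\"uck \cite{llp}. That theorem concerns finite groups. For groups of positive dimension we therefore obtain coherent norms, but we do not claim a point-set model.

\vspace{3mm}
Here is the plan. Section \ref{sdef} contains the definitions and the results we quote. Section \ref{ssheaf} compares modules with sheaves on the universal elliptic curve, and Section \ref{srig} proves the rigidity statements. In Section \ref{siso} we obtain norms from isogenies, and in Section \ref{smain} we prove the main theorem. Section \ref{sco} treats coefficients and orientations, and Section \ref{sbt} treats Barsotti-Tate cohomology. The Appendix constructs the norm functors for compact Lie groups.

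\section{Normed rings and global TMF}\label{sdef}

All categories are $\infty$-categories. We write $\mathcal P$ for the category of stable presentably symmetric monoidal categories, $M^\vee$ for the dual of $M$, $\T$ for the circle group, and $A^*=\Hom(A,\T)$.

Let $\Glo$ be the global orbit category. It has an object $\B G$ for each compact Lie group $G$, and $\Map(\B H,\B G)=\Hom(H,G)_{hG}$. Let $\Tor\subset\Ab\subset\Glo$ be the full subcategories of tori and of abelian groups. Presheaves on $\Glo$ are called global spaces. A $G$-space $U$ is the same thing as a faithful map $U\mm G\to\B G$ of global spaces \cite{gm,lnp}.

Let $\mathbb O$ be the category of finite disjoint unions of objects of $\Glo$. A map in $\mathbb O$ is a {\em covering} if over each component $\B G$ it is given by a finite $G$-set. Let $\Span$ be the category of spans $X'\leftarrow X\to Y$ in $\mathbb O$ whose forward map is a covering. Genuine equivariant spectra form a product-preserving functor $X\mapsto\Sp_X$ from $\Span$ to symmetric monoidal categories. For finite groups this is in \cite[Section 9]{bh}; for the general case see the Appendix.

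A backward map $\beta$ acts by restriction and inflation $\beta^*$, with right adjoint $\beta_*$. A covering $f$ acts by the norm $f_\otimes$, which for a fold map is the smash product. For a covering $f:\B H\to\B G$ and the inclusion $a_V:S^0\to S^V$, we have
\begin{equation}\label{enorm}
f_\otimes(a_V)=a_{\mathrm{Ind}_H^GV},\qquad
\Phi^Df_\otimes\simeq\Phi^{D\cap H}\ \text{ if $D$ is transitive on $G/H$.}
\end{equation}

A {\em system} $Q$ on a category $I$ over $\mathbb O$ is a section, over $I^{op}$, of the cocartesian fibration with fibers $\CAlg(\Sp_Z)$. It consists of rings $Q_Z$ and coherent ring maps $\beta^*Q_Z\to Q_W$ for $\beta:W\to Z$. We call $Q$ {\em regular} if these maps are equivalences for faithful $\beta$. Kan extensions of sections always mean relative Kan extensions \cite[4.3.2]{htt}.

By \cite{lnp}, a {\em global $E_\infty$-ring} is a regular system on $\mathbb O$. A {\em normed structure} on it is an extension of this section from $\mathbb O^{op}$ to $\Span$. We use the following two results of \cite{llp}. Ultra-commutative global ring spectra for finite groups are equivalent to sections of $X\mapsto\Sp_X$, over spans of finite groupoids with faithful forward maps, which are cocartesian on faithful backward maps. Strictly commutative $G$-ring spectra, for $G$ finite, are equivalent to such sections over spans of finite $G$-sets. A normed structure restricts to objects of both kinds.

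\vspace{3mm}
Fix a set of primes to be inverted, which may be empty. Let $\MM$ be the moduli stack of oriented elliptic curves over $E_\infty$-rings in which these primes are invertible \cite[Proposition 7.2.10]{ell2}. Let $\EE\to\MM$ be the universal curve, and $\TMF=\Gamma(\MM,\OO)$. We quote three facts.

\begin{itemize}
\item[(E1)] \cite[Section 7]{mm} The functor $\Gamma:\QCoh(\MM)\to\Mod_{\TMF}$ is an equivalence. The underlying ordinary stack of $\MM$ is flat and affine over the stack $\MM_{FG}$ of formal groups.

\item[(E2)] \cite[Section 3]{gm} Preoriented abelian group objects $E$ are equivalent to functors on $\Tor$ preserving finite products, by $E(\B\T^n)=E^n$. The functor extends to $\Ab$, with $E(\B A)=\Hom(A^*,E)$.

\item[(E3)] (\cite{gm,glp}; see also \cite[Theorem A]{lmn}.) Put $\QQ(Z)=\QCoh(\EE(Z))$. There is a transformation $\lambda:\Sp\to\QQ$ of functors $\Tor^{op}\to\mathcal P$ which takes the algebra $\T_+^\vee$ to the structure sheaf of the zero section. Applying the right adjoints of $\lambda$ to the structure sheaves gives a system on $\Tor$. This is the restriction of a regular system $R$ on $\Ab$.
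\end{itemize}

As usual, $R$ is extended to a global $E_\infty$-ring by right induction from abelian groups. Thus $R_G\simeq F(E\mathcal{A}b_+,R_G)$, where $\mathcal Ab$ is the family of abelian subgroups of $G$. This $R$ is {\em global $\TMF$}. We put $\RR(Z)=\Mod_{R_Z}(\Sp_Z)$.

On an elliptic curve with zero section $e$, let $\OO(1)$ be the inverse of the fiber of $\OO\to e_*\OO$, and let $a:\OO\to\OO(1)$ be the canonical section. If $\tau$ is the standard character of $\T$, then $\lambda(a_\tau)=a$ by (E3).

All stacks below are quasi-compact with affine diagonal. For powers of an elliptic curve, we use base change, the projection formula, the K\"unneth formula for $\QCoh$, and the fact that direct image to the base preserves perfect complexes \cite{sag}. An elliptic curve over an $E_\infty$-ring is defined over its connective cover, so these follow from the connective statements.

We also use the following consequence of \cite[4.8.5]{ha}.
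\begin{itemize}
\item[(F)] Let $\nu:\mathcal A\to\mathcal F$ be a map of diagrams in $\mathcal P$, and let $Q$ be a section of $\CAlg(\mathcal A)$. The space of factorizations of $\nu$ through $\mathcal A\to\Mod_Q(\mathcal A)$ is the space of maps $\nu Q\to 1$ of sections of $\CAlg(\mathcal F)$.
\end{itemize}

\section{On sheaves over the universal elliptic curve}\label{ssheaf}

The first two lemmas are essentially known (see \cite{glp} and the discussion after Theorem C of \cite{lmn}). We prove them in the form needed here.

\begin{lemma}\label{ltori}
Let $\mathcal F:\Ab^{op}\to\mathcal P$ be a functor. A section of $\CAlg(\mathcal F)$ which is cocartesian on faithful maps is left Kan extended from $\Tor^{op}$. The functor $\QQ:\Ab^{op}\to\mathcal P$ is also left Kan extended from $\Tor^{op}$.
\end{lemma}

\begin{proof}
Embed $A$ in a torus $T_0$. Let $T_\bullet$ be the cosimplicial torus dual to the \v{C}ech nerve of $T_0^*\to A^*$, so that $T_n\cong T_0\times(T_0/A)^n$. For a torus $T$ we have $\Map(\B A,\B T)=\Hom(A,T)\times BT$, naturally in $A$. Hence
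$$|\Map(\B T_\bullet,\B T)|\simeq\Map(\B A,\B T).$$
By Quillen's Theorem A, left Kan extensions from $\Tor^{op}$ are computed at $\B A$ by geometric realization over $T_\bullet$.

All the maps $A\to T_n$ are injective. For a section as in the statement, the simplicial object is therefore constant, with the required value. For $\QQ$, the K\"unneth formula identifies it with the bar construction for $\QQ(\B T_0)\otimes_{\QQ(\B(T_0/A))}\QQ(*)$. This is $\QQ(\B A)$, because the zero section is an affine morphism.
\end{proof}

\begin{lemma}\label{lmod}
The transformation $\lambda$ induces an equivalence $\RR\simeq\QQ$ on $\Tor^{op}$. Its inverse extends to a transformation $\theta:\QQ\to\RR$ on $\Ab^{op}$.
\end{lemma}

\begin{proof}
By (E1), the unit of $\QQ(\B T)$ is compact. So the right adjoint of $\lambda$ preserves colimits and satisfies the projection formula. By \cite[Proposition 5.29]{mnn}, it remains to show that it is conservative.

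The image of $\lambda$ contains all $\OO(d_1)\boxtimes\dots\boxtimes\OO(d_n)$. By (E1) and induction on $n$, it suffices to show that a sheaf $M$ on an elliptic curve $\pi:E\to V$ is zero if $\pi_*M(d)=0$ for all $d$. The cofiber of $a:M(-1)\to M$ gives $e^*M=0$. Hence $M\simeq M[a^{-1}]$ is a direct image from $E\smallsetminus 0$. This open set is affine over $V$, so $M=0$.

The last assertion follows from Lemma \ref{ltori}.
\end{proof}

Let $A\subset T_0$ with $T_0$ a torus, and let $T$ be another torus. Write $\pi$ for the projections $A\times T\to A$ and $T_0\times T\to T_0$. On module categories, $\pi_*$ is the $T$-fixed point functor, so it commutes with restriction from $T_0$ to $A$. Over $T_0$, Lemma \ref{lmod} identifies it with direct image along $\EE(\B T_0)\times_\MM\EE(\B T)\to\EE(\B T_0)$. We record three observations.

\begin{itemize}
\item[(O1)] If $M\in\RR(\B(T_0\times T))$ is compact, then $\pi_*\res M\in\RR(\B A)$ is dualizable. This is where we use that $\EE$ is proper.
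\item[(O2)] If $M\in\RR(\B T)$ has pullback $M'\in\RR(\B(A\times T))$, then the map $R_A\otimes_{\TMF}M^T\to\pi_*M'$ is an equivalence. Over $T_0$ this is base change.
\item[(O3)] If $D\subset A\times T$ projects onto $A$, then $(A\times T)/D$ is the restriction of a $(T_0\times T)$-orbit. Indeed, it is a quotient group of $T$, hence a torus, so the quotient homomorphism extends to $T_0\times T$.
\end{itemize}

\begin{lemma}\label{llim}
For every map $\alpha:Z\to Y$ in $\Ab$, the base change functor $\alpha^*:\RR(Y)\to\RR(Z)$ preserves limits.
\end{lemma}

\begin{proof}
Restriction to a subgroup preserves limits. Every homomorphism to $A$ factors as an injection followed by a projection $\pi:A\times T\to A$. So it suffices to show that $N\mapsto(\pi^*N)^D$ preserves limits for each closed $D\subset A\times T$.

After restricting to the image of $D$ in $A$, we may assume that $D$ projects onto $A$. Put $M=R_{A\times T}\otimes((A\times T)/D)_+^\vee$. The projection formula gives
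$$(\pi^*N)^D\simeq(\pi_*M\otimes_{R_A}N)^A.$$
The module $\pi_*M$ is dualizable by (O1) and (O3).
\end{proof}

\section{Rigidity}\label{srig}

Call an $E_\infty$-ring $k$ {\em admissible} if it receives a map from $\OO(U)$ for some affine $U$ \'etale over $\MM$. No evenness or finiteness is assumed. The next lemma is a case of the reconstruction theorem of \cite{bdlaff}.

\begin{lemma}\label{lpoint}
If $k$ is admissible, then
$$\Map(\Spec k,\MM)\simeq\Map_{\CAlg}(\TMF,k)\simeq\Map_{\mathcal P}(\QQ(*),\Mod_k).$$
\end{lemma}

\begin{proof}
If $V$ is also affine and \'etale over $\MM$, Landweber exactness gives $\Spec\pi_0(\OO(V)\otimes\OO(U))=V\times_{\MM_{FG}}U$. By (E1), the underlying ordinary stack of $\MM\times\Spec\OO(U)$ is therefore an affine scheme. So $\MM\times\Spec\OO(U)$ is affine, and hence so is $\MM\times\Spec k$. Its ring of functions is $\TMF\otimes k$, since $\Gamma$ preserves colimits. Taking sections over $\Spec k$ gives the first equivalence. The second follows from (E1).
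\end{proof}

In this section, $E'$ is an oriented elliptic curve over an admissible ring $k$, and $\QQ'(\B T)=\QCoh(E'(\B T))$.

Consider a transformation $\phi$ between two of the functors $\Sp,\QQ,\QQ'$ on $\Tor^{op}$. Borrowing a term from \cite{lmn}, we call $\phi$ {\em monic} if for $e:*\to\B\T$ the Beck-Chevalley map $\phi(e_*1)\to e_*1$ is an equivalence. Taking exterior powers, the same then holds for every torus. If $\phi$ is monic, then $\psi$ is monic if and only if $\psi\phi$ is.

The transformation $\lambda$ is monic. Indeed, $\OO\to e_*\OO$ is onto on homotopy sheaves, so every self-map of $e_*\OO$ under $\OO$ is an equivalence. The following lemma should be compared with \cite[Theorem B.3.10]{lmn}.

\begin{lemma}\label{lrig1}
The space of monic transformations $\nu:\Sp\to\QQ'$ is empty or contractible.
\end{lemma}

\begin{proof}
Let $\UU$ be the full subcategory of arrows of global spaces of the form $U\mm T\to\B T$, with $T$ a torus and $U$ a finite $T$-complex. A transformation $\nu$ gives a functor $h$ over $\Tor^{op}$, from $\UU^{op}$ to the total category of $\CAlg(\QQ')$, by
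$$h(T,U)=\nu_T(U_+^\vee).$$

The map $\nu\mapsto h$ is an inclusion of path components. Indeed, by the universal property of $\Sp_T$ \cite[Appendix C]{gm}, maps out of $\Sp_T$ in $\mathcal P$ form a union of components of the space of symmetric monoidal functors on finite $T$-complexes. These functors have dualizable values, so we may dualize them. A symmetric monoidal functor out of a cocartesian monoidal category is the same as a functor to commutative algebras preserving finite coproducts. All of this is natural in the source and the target, so it passes to natural transformations.

Consider the full subcategories
$$\UU_0=\{*\to *\}\ \subset\ \UU_1=\{*\to\B T\}\ \subset\ \UU_2=\{\B C\to\B T\}\ \subset\ \UU.$$
On $\UU_0$, the value of $h$ is the initial algebra. If $\nu$ is monic, each further stage is a Kan extension of the preceding one, as we now check.

The object of $\UU_0$ is initial in $\UU_1$. So $h|\UU_1^{op}$ is right Kan extended from $\UU_0^{op}$ exactly when $\nu_T(T_+^\vee)\to e_*1$ is an equivalence for all $T$. This is the monic condition.

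The space of maps from $(\B C\to\B T)$ to $(*\to\B T')$ is $\Hom(T/C,T')$. So $\UU_1$ is reflective in $\UU_2$, with reflection $(*\to\B(T/C))$. The $T$-space $T/C$ is inflated from the free $T/C$-orbit, so $h$ takes the unit of the reflection to a cocartesian arrow. Thus $h|\UU_2^{op}$ is left Kan extended from $\UU_1^{op}$.

Finally, among the objects of $\UU_2$ over $(T,U)$, those given by $T$-orbits over $U$ are cofinal. A left adjoint to their inclusion takes the image of the isotropy group in $T$. Since $h(T,-)$ takes finite colimits to limits, $h$ is right Kan extended from $\UU_2^{op}$.

The lemma follows from the uniqueness of Kan extensions \cite[4.3.2.15]{htt}.
\end{proof}

\begin{lemma}\label{lrig2}
The space of monic transformations $F:\QQ\to\QQ'$ is contractible. It contains the pullback along the classifying map of $E'$.
\end{lemma}

\begin{proof}
By Lemma \ref{lpoint}, the value of $F$ at the trivial torus is the same as an oriented elliptic curve $E''$ over $k$. Fix $E''$. Then $F$ amounts to a $k$-linear transformation $\QCoh(E''(-))\to\QCoh(E'(-))$. We show that the monic ones form the space of isomorphisms $E'\simeq E''$ of oriented elliptic curves. This suffices, since the space of pairs consisting of $E''$ and such an isomorphism is contractible.

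Let $V$ be a power of $E''$, with diagonal $\delta$, and let $u,v:V'\to V$ be maps over $k$. Since $\delta$ is affine, homotopies $u\simeq v$ are the same as algebra maps $(u,v)^*\delta_*\OO\to\OO$. By the K\"unneth formula and (F), so are $k$-linear symmetric monoidal equivalences $u^*\simeq v^*$. Hence $u\mapsto u^*$ is an inclusion of path components. Call the functors in its image {\em geometric}. This condition is Zariski local on $V'$.

Let $F$ be monic, so that $F_\T$ preserves $e_*\OO$, $\OO(1)$ and $a$. We claim that $F_\T$ is geometric. After localizing $k$, choose a section $s$ of $\OO(2)$ on $E''$ which is invertible along the zero section. A Weierstrass coordinate provides one: it lifts to the spectral curve because $\OO(2)$ has no $H^1$. The open sets $V_a$, $V_s$ on which $a$, $s$ are invertible are affine.

The map $s\otimes e_*\OO$ is an equivalence, and hence so is $F_\T(s)\otimes e_*\OO$. Thus the open sets of $E'$ on which $a$ and $F_\T(s)$ are invertible cover $E'$. On these two sets, $F_\T$ factors through modules over $\OO[a^{-1}]$ and $\OO[s^{-1}]$ respectively, that is, through $\QCoh(V_a)$ and $\QCoh(V_s)$. As $V_a$ and $V_s$ are affine, the claim follows.

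By naturality for the projections, $F_{\T^n}$ is the tensor power of $F_\T$, so it is geometric too. By (E2), monic transformations are therefore the same as preoriented homomorphisms $u:E'\to E''$ for which $u^*e_*\OO\to e_*\OO$ is an equivalence. Such a $u$ has trivial kernel on the underlying ordinary curves, so it is an isomorphism there. By flatness over $k$, it is an equivalence. Conversely, every isomorphism satisfies the condition.
\end{proof}

\begin{corollary}\label{crig}
If $\nu:\Sp\to\QQ'$ is monic, the space of factorizations of $\nu$ through $\Sp\to\RR$ on $\Tor^{op}$ is contractible. At the trivial torus, the factorization is given by the map $\TMF\to k$ classifying $E'$.
\end{corollary}

\begin{proof}
Identify $\Sp\to\RR$ with $\lambda$ by Lemma \ref{lmod}. If $F\lambda\simeq\nu$, then $F$ is monic. So the space in question is a fiber of a map between the contractible spaces of Lemmas \ref{lrig2} and \ref{lrig1}.
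\end{proof}

\section{Norms from isogenies}\label{siso}

Let $f:X\to Y$ be a covering. For $Z\to Y$, let $f_Z:X_Z\to Z$ be its pullback. Norms commute with base change, so we have a system $N_fR$ on $\mathbb O_{/Y}$ given by
$$(N_fR)_Z=(f_Z)_\otimes R_{X_Z}.$$

Now let $Y=\B A$ with $A$ abelian. An algebra $S\in\CAlg(\RR(Y))$ gives a regular system $\underline S$ on $\Ab_{/Y}$. Its value at $\alpha:Z\to Y$ is the base change $\alpha^*S\in\CAlg(\RR(Z))$. Define
$$P_f(S)=\Map(N_fR,\underline S),$$
the space of maps of systems on $\Ab_{/Y}$. Limits of systems are computed objectwise, so Lemma \ref{llim} shows that
\begin{equation}\label{elim}
\text{the functor $S\mapsto P_f(S)$ preserves limits.}
\end{equation}

\begin{proposition}\label{ptop}
If $S$ restricts to zero on all proper closed subgroups of $A$, then $P_f(S)$ is contractible.
\end{proposition}

\begin{proof}
{\em Step 1: Reductions.} The system $N_fR$ is the coproduct of the corresponding systems for the components of $X$. So we may assume that $X=\B H$, with $H\subset A$ of finite index. Put $K=(A/H)^*\subset A^*$.

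Taking fixed points identifies the $A$-spectra which vanish on proper subgroups with ordinary spectra. Put $k=S^A$, so that $\Mod_S(\Sp_A)\simeq\Mod_k$. By (E1), $k$ is the limit of the rings $k\otimes_{\TMF}\OO(U)$ over the affine \'etale $U\to\MM$. By \eqref{elim}, we may assume that $k$ is admissible.

Let $J\subset\Ab_{/Y}$ be the full subcategory of the $\B C\to\B A$ with $C\to A$ onto. The system $\underline S$ is zero outside $J$, and no object of $J$ maps to an object outside $J$. Hence $\underline S$ is right Kan extended from $J^{op}$, and we may compute $P_f(S)$ on $J$.

\vspace{2mm}
{\em Step 2: The norm becomes exact.} Define $\rho:J\to\Ab$ by $\rho(Z)=X_Z$. Thus $\rho(\B C)=\B C'$, where $C'\subset C$ is the preimage of $H$. Put $\DD(Z)=\Mod_{\underline S_Z}(\Sp_Z)$, and
$$\mu_Z:\Sp_{\rho Z}\to\DD(Z),\qquad \mu_Z(M)=\underline S_Z\otimes(f_Z)_\otimes M.$$

This functor preserves colimits. To see this, apply $\Phi^D$ for a closed subgroup $D\subset C$. If $D$ does not map onto $A$, the result is zero. If it does, then $D$ is transitive on $C/C'$, and the result is $\Phi^D\underline S_Z\otimes\Phi^{D\cap C'}M$ by \eqref{enorm}.

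So $\mu:\rho^*\Sp\to\DD$ is a map of diagrams in $\mathcal P$. Let $\nu:\Sp\to\rho_*\DD$ be its adjoint, where $\rho_*$ is right Kan extension from $J^{op}$ to $\Ab^{op}$. By (F), $P_f(S)$ is the space of factorizations of $\mu$ through $\rho^*\RR$. By adjunction, it is the space of factorizations of $\nu$ through $\RR$. By (F) and Lemma \ref{ltori} applied to $\nu R$, we may restrict to tori:
\begin{equation}\label{efact}
P_f(S)\simeq\{\text{factorizations of $\nu$ through $\RR$ on $\Tor^{op}$}\}.
\end{equation}

\vspace{2mm}
{\em Step 3: The categories $\DD(Y\times\B T)$.} Choose a finite set of non-trivial characters of $A$ which generates $A^*$ and contains all non-trivial elements of $K$. Let $W\subset\EE(Y)=\Hom(A^*,\EE)$ be the open substack on which these characters map into $\EE\smallsetminus0$. It is affine over a power of $\EE\smallsetminus 0$, hence over $\MM$.

For a non-trivial character $\chi$, the map $S\otimes a_\chi$ is an equivalence. Hence the composite $\QQ(Y)\to\RR(Y)\to\Mod_k$ factors through $\QCoh(W)$. By Lemma \ref{lpoint}, it is pullback along a point $x:\Spec k\to W$. We thus have an oriented elliptic curve $E$ over $k$ and a homomorphism $x:A^*\to E$, which is injective on $K$ in every fiber.

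For $Z\in J$, put $E_Z=\EE(Z)\times_{\EE(Y)}\Spec k$. Base change of $\theta$ gives a natural map
$$\theta_k:\QCoh(E_Z)=\QQ(Z)\otimes_{\QQ(Y)}\Mod_k\longrightarrow\RR(Z)\otimes_{\RR(Y)}\Mod_k=\DD(Z).$$
We claim that it is an equivalence for $Z=Y\times\B T$, in which case $E_Z=E(\B T)$.

Both sides have compact units. The source is generated by the pullbacks of the compact objects $M\in\QQ(\B T)\simeq\RR(\B T)$, and these are closed under duals and tensor products. The spectrum of maps from the unit to the pullback of $M$ is $k\otimes_{\TMF}M^T$ on both sides. On the left this is base change, and on the right it follows from (O2) and the projection formula. So $\theta_k$ is fully faithful.

The target is generated by the orbits $(A\times T)/D$ with $D$ projecting onto $A$, since the other orbits become zero. These lie in the image by (O3) and Lemma \ref{lmod}. This proves the claim.

\vspace{2mm}
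{\em Step 4: The quotient curve.} The finite group $K_T=\Hom(A/H,T)$ acts on $A\times T$ by the shears $(g,t)\mapsto(g,\chi(g)t)$. They lie over $A$ and fix $H\times T$ pointwise. For $\B C\in J$ we have $C/C'=A/H$, and so an exact sequence
$$0\to K_T\to\Hom(C,T)\to\Hom(C',T)\to0.$$
Hence the presheaf $Z\mapsto\Map(\rho Z,\B T)$ on $J$ is the homotopy quotient by $K_T$ of the presheaf represented by $Y\times\B T$. Kan extensions along $\rho$ are therefore computed at $\B T$ by $K_T$-homotopy orbits or fixed points of the value at $Y\times\B T$.

Let $E'$ be the left Kan extension of $Z\mapsto E_Z$ along $\rho$, formed in \'etale sheaves over $k$ and restricted to $\Tor$. Then
$$E'(\B T)=E(\B T)/K_T,$$
and the quotient maps form a natural transformation $q:E\to E'$. The functor $E'$ preserves finite products. By (E2) it is a preoriented abelian group object, and $q$ is a preoriented homomorphism.

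The group $K_\T=K$ acts on $E$ freely, by translation by the points $x(\chi)$. So $q$ is finite \'etale, $E'$ is flat over $k$, and its underlying ordinary scheme is the quotient elliptic curve. Thus $E'$ is an elliptic curve over $k$. It is oriented, because $q$ identifies the dualizing lines of $E$ and $E'$, compatibly with the Bott maps. Step 3 and \'etale descent give
$$\rho_*\DD\simeq\QCoh(E'(-))\quad\text{on }\Tor^{op}.$$

\vspace{2mm}
{\em Step 5: The transformation $\nu$ is monic.} By construction, $q^*\nu_\T$ is inflation to $H\times\T$ followed by $\mu_{Y\times\B\T}$. Induction from $H\times\T$ to $A\times\T$ takes $\tau$ to $\bigoplus_{\chi\in K}\chi\tau$. By \eqref{enorm},
$$q^*\nu_\T(a_\tau)=\bigotimes_{\chi\in K}a_{\chi\tau}.$$
By naturality of $\theta$, the map $a_{\chi\tau}$ corresponds to the pullback of $a$ under translation by $x(\chi)$.

Since $\nu_\T$ is exact, $q^*\nu_\T(\T_+^\vee)$ is locally the cofiber of multiplication on $\OO_E$ by an equation of the divisor $\sum_{\chi\in K}[-x(\chi)]=\ker q$. The same holds for $q^*e_*\OO$. This divisor is flat over the base. So the homotopy sheaves of both objects are the quotient of $\pi_*\OO_E$ by the ideal of $\ker q$.

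The pullback of the Beck-Chevalley map is a map between these objects under $\OO_E$, so it is an equivalence. As $q^*$ is conservative, $\nu$ is monic. By Corollary \ref{crig}, the space \eqref{efact} is contractible.
\end{proof}

\section{Isotropy separation. Construction of the normed structure}\label{smain}

Let $Q$ be a regular system on $\Glo_{/\B G}$, or on $\Ab_{/\B G}$ if $G$ is abelian. For a $G$-space $U$, we have
\begin{equation}\label{ekan}
\lim_{W\to U\mm G,\ W\in\Ab}(W\to\B G)_*Q_W\simeq F((U\times E\mathcal Ab)_+,Q_{\B G}).
\end{equation}
Indeed, factoring homomorphisms through their images shows that the $W$ which are faithful over $\B G$ are cofinal. These are the orbits $G/D\to U$ with $D$ abelian, and the corresponding term is $F(G/D_+,Q_{\B G})$.

\begin{proposition}\label{pall}
For every covering $f:X\to Y$, the space of maps $N_fR\to R$ of systems on $\mathbb O_{/Y}$ is contractible.
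\end{proposition}

\begin{proof}
First let $Y=\B A$ with $A$ abelian. We show that $P_f(S)$ is contractible for all $f$ and all $S\in\CAlg(\RR(Y))$. Closed subgroups satisfy the descending chain condition, so we may assume this for all proper closed subgroups $A'\subset A$.

Let $j:\B A'\to\B A$ be the inclusion, and let $f'$ be the pullback of $f$. Restriction of systems $j^*$ has a right adjoint $j_*$, given by right Kan extension. For $\alpha:Z\to Y$ in $\Ab$, formula \eqref{ekan} gives
$$(j_*j^*\underline S)_Z\simeq F(\alpha^*(A/A')_+,\underline S_Z).$$
Since $A/A'_+$ is dualizable, the canonical map $\underline{F(A/A'_+,S)}\to j_*j^*\underline S$ is an equivalence. Also $j^*N_fR=N_{f'}R$. Therefore
$$P_f(F(A/A'_+,S))\simeq P_{f'}(\res^A_{A'}S)\simeq *.$$

Let $\mathcal F$ be the family of proper closed subgroups. The algebra $\widehat S=F(E\mathcal F_+,S)$ is a limit of algebras $F(A/A'_+,S)$, so $P_f(\widehat S)\simeq*$ by \eqref{elim}. Consider the pullback square of algebras
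$$\begin{array}{ccc}
S&\longrightarrow&\widetilde{E\mathcal F}\otimes S\\
\downarrow&&\downarrow\\
\widehat S&\longrightarrow&\widetilde{E\mathcal F}\otimes\widehat S.
\end{array}$$
Proposition \ref{ptop} applies to both algebras on the right. By \eqref{elim}, $P_f(S)\simeq *$.

Now let $Y$ be arbitrary. By \eqref{ekan} with $U=*$, the system $R$ on $\mathbb O_{/Y}$ is right Kan extended from $\Ab_{/Y}$. Every category is the colimit of its slices. The space in the statement is therefore the limit, over $Z\in\Ab_{/Y}$, of the contractible spaces $P_{f_Z}(R_Z)$.
\end{proof}

\begin{lemma}\label{lext}
Let $Q$ be a global $E_\infty$-ring. Suppose that for every covering $f:X\to Y$, the space of maps $N_fQ\to Q$ of systems on $\mathbb O_{/Y}$ is contractible. Then the space of normed structures on $Q$ is contractible.
\end{lemma}

\begin{proof}
Let $\mathcal C\to\Span$ be the cocartesian fibration with fibers $\CAlg(\Sp_X)$. Let $\mathcal A$ be the full subcategory of the arrow category of $\Span$ on the backward maps, with source and target functors $s,t$.

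Backward and forward maps form a factorization system on $\Span$ \cite{hhln}. Hence $s$ is a cartesian fibration, with fiber $(\mathbb O_{/Y})^{op}$ over $Y$. Over a span $\sigma=(X'\leftarrow X\xrightarrow{f}Y)$, the cartesian arrow ending at $Y\leftarrow Z$ starts at $X'\leftarrow X_Z$. Its image under $t$ is the forward map $f_Z$.

Cartesian fibrations are exponentiable \cite[B.3, B.4]{ha}. So there is a category $\mathcal X$ over $\Span$ with
$$\mathrm{Fun}_{\Span}(I,\mathcal X)\simeq\mathrm{Fun}_{\Span}(I\times_{\Span,s}\mathcal A,\ \mathcal C),$$
where the fiber product maps to $\Span$ through $t$. The objects of $\mathcal X$ over $Y$ are the systems on $\mathbb O_{/Y}$. Let $\mathcal X_0\subset\mathcal X$ be the full subcategory on the restrictions of $Q$.

A cartesian fibration over an arrow is the mapping cylinder of its transport functor. So the space of maps in $\mathcal X_0$ over $\sigma$ is the space of maps $N_fQ\to Q$ on $\mathbb O_{/Y}$. By hypothesis, $\mathcal X_0\to\Span$ is an equivalence.

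Composition with $t$ takes sections of $\mathcal C$ to sections of $\mathcal X$. Restriction to identity arrows is a retraction of this map. The same holds, compatibly, over $\mathbb O^{op}$, because $\mathbb O^{op}\times_{\Span,s}\mathcal A$ is the arrow category of $\mathbb O^{op}$. The space of extensions of $Q$ to $\Span$ is thus a retract of the space of extensions of $Q\circ t$. The latter extensions take values in $\mathcal X_0$, so they form a contractible space.
\end{proof}

We arrive at our main result.

\begin{theorem}\label{tmain}
Let $R$ be global $\TMF$, with any set of primes (possibly none) inverted.
\begin{enumerate}
\item The space of normed structures on $R$ is contractible.
\item Restricted to finite groups, $R$ is represented by an ultra-commutative global ring spectrum. For every finite group $G$, $R_G$ is represented by a strictly commutative $G$-ring spectrum.
\item Let $A$ be finite abelian and $k$ admissible. A ring map $\Phi^AR\to k$ determines an oriented elliptic curve $E$ over $k$ and an embedding $A^*\subset E$. The composite
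$$\TMF\simeq\Phi^AN_e^A\TMF\longrightarrow\Phi^AR\longrightarrow k$$
classifies $E/A^*$.
\end{enumerate}
\end{theorem}

\begin{proof}
Part (1) follows from Proposition \ref{pall} and Lemma \ref{lext}. Part (2) follows from (1) and the results of \cite{llp} quoted in Section \ref{sdef}.

For (3), let $f:*\to\B A$, and let $S$ be the $R_A$-algebra which vanishes on proper subgroups and has $S^A=k$. The normed structure gives a point of $P_f(S)$. Under \eqref{efact}, its value at the trivial torus is the displayed composite. By Corollary \ref{crig}, this classifies the curve $E'=E/A^*$ constructed in Step 4 of Proposition \ref{ptop}.
\end{proof}

\Comment The uniqueness in (1) concerns the structure for all compact Lie groups together. We do not claim that $R_G$ has only one normed structure for a single finite group $G$.

\section{Coefficients. Complex orientation}\label{sco}

In this section we invert $2$ and $3$. Let $E_0$ be the curve $y^2=4x^3-g_2x-g_3$ over the graded ring $\pi_*\TMF=\Z[1/6][g_2,g_3,\Delta^{-1}]$. As in \cite[Sections 3, 4]{hks}, we adjoin no further periodicity generator.

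\begin{corollary}\label{chks}
For every finite abelian group $A$, the strictly commutative $A$-ring spectrum $R_A$ has coefficient ring $\OO_{\Hom(A^*,E_0)}$. If $|A|$ is prime to $6$, then $R_A$ is complex-oriented. Its equivariant formal group is then the one Strickland \cite{strick} associates with $E_0$, namely the completion of $\Hom(A^*,E_0)\times E_0$ along the tautological sections.
\end{corollary}

\begin{proof}
Embed $A$ in a torus $T$. By naturality for $T\to T/A$, the functor $\lambda$ takes $(T/A)_+^\vee$ to the structure sheaf of $\EE(\B A)$. This stack is finite and flat over $\MM$. The underlying stack of $\MM$ is $\Spec(\pi_*\TMF)/\mathbb G_m$, which has no higher quasi-coherent cohomology. So the descent spectral sequence gives the stated coefficients.

Let $V$ be a sum of characters $\chi$ of $A$, and extend it to $T$. Its projective space satisfies $P(V)\mm A=(T/A\times S(V\otimes\tau))\mm(T\times\T)$. Applying $\lambda$ in the same way, $R_A^*P(V)$ is the ring of functions on the divisor $\sum[-\varphi(\chi)]$ in $\Hom(A^*,E_0)\times E_0$, where $\varphi$ is the tautological homomorphism. The limit over $V$ identifies $R_A^*(\mathbb CP^\infty_A)$ with the functions on the stated completion. Naturality for the multiplication $\T\times\T\to\T$ identifies the coproduct with addition on $E_0$.

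Let $\psi_2,\psi_3$ be the division polynomials. They have poles of order $3$ and $8$ at the origin. So the homogeneous function $z=\psi_3/\psi_2^3$ generates the ideal of the origin away from the points of exact order $2$ or $3$. If $|A|$ is prime to $6$, this open set contains all the sections $\varphi(\chi)$. Then $z$ is a coordinate on the completion, and it trivializes $\varphi(\chi)^*\OO(-1)$ up to a double suspension. Applying $\theta$, its restrictions to the spheres $P(1\oplus\chi)$ are Thom classes. Thus $z$ is a complex orientation in the sense of \cite{cgk}.
\end{proof}

For $A=\Z/p^r$ and $p>3$, these are the coefficients and the equivariant formal group which \cite{hks} realizes by a homotopy commutative ring spectrum.

\section{Further observations: Barsotti-Tate cohomology}\label{sbt}

Let $G_0$ be a one-dimensional formal group of finite height $h$ over a perfect field of characteristic $p$. Let $\widetilde G$ be the universal deformation of $G_0\times(\Q_p/\Z_p)^m$. Its tempered cohomology \cite{ell2,ell3,glp} is a global $E_\infty$-ring $\mathcal B$ for finite abelian groups. This is the global form of Barsotti-Tate cohomology. Naturally in the finite abelian $p$-group $A$, we have
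$$\pi_*^A\mathcal B=\OO_{\Hom(A^*,\widetilde G)}[u,u^{-1}].$$

Put $L=\Z_p^m$. The ring $\pi_0^A\mathcal B$ is a product of local rings, indexed by the points of the special fiber, that is, by the homomorphisms $\alpha:L\to A$. Let $e_\alpha$ be the corresponding idempotents. The orientation of $\widetilde G$ says that $e_0\mathcal B_{\Z/p}$ is Borel cohomology. We use only these properties of $\mathcal B$.

\begin{theorem}\label{tbt}
Suppose that $\mathcal B$ has a normed structure for finite abelian $p$-groups. Then some subgroup of $GL_m(\Q_p)$ acts simply transitively on the lattices in $\Q_p^m$, and $m\leq8$.
\end{theorem}

\begin{proof}
If $\alpha:L\to A$ is onto, then $e_\alpha$ restricts to zero on proper subgroups. So $e_\alpha\Phi^A\mathcal B=e_\alpha\mathcal B^A$. This ring has local $\pi_0$ and is not $K(h)$-acyclic.

If $\alpha$ is not onto, some surjection $A\to\Z/p$ kills its image. Inflation makes $e_\alpha\Phi^A\mathcal B$ an algebra over the Tate spectrum $e_0\Phi^{\Z/p}\mathcal B$. The latter is $K(h)$-acyclic, because $[p](x)$ is a unit multiple of $x^{p^h}$ modulo $(p,v_1,\dots,v_{h-1})$.

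Let $\alpha$ be onto and $H\subset A$. The norm gives a ring map $\Phi^H\mathcal B\to e_\alpha\Phi^A\mathcal B$. It sends exactly one $e_\beta$ to $1$, and this $\beta:L\to H$ is onto by the preceding paragraphs. Write $\beta=n_H(\alpha)$. Norms are transitive and commute with inflation, so
$$n_{H'}(n_H(\alpha))=n_{H'}(\alpha),\qquad \pi\circ n_{\pi^{-1}H}(\alpha')=n_H(\pi\alpha')$$
for $H'\subset H$ and surjections $\alpha':L\to A'$, $\pi:A'\to A$.

By the second identity, we can pass to the limit over the finite quotients of $L$. For each lattice $L'\subset L$ we obtain a surjection $\phi_{L'}:L\to L'$, such that $n_H(\alpha)=\alpha\phi_{\alpha^{-1}H}$. Regard $\phi_{L'}$ as an element of $GL_m(\Q_p)$. We have $\phi_L=1$, and the first identity becomes
$$\phi_{L''}=\phi_{L'}\,\phi_{\phi_{L'}^{-1}L''}\qquad(L''\subset L'\subset L).$$
Hence the $\phi_{L'}$ form a monoid $M$. Moreover, if $\phi,\psi\in M$ and $\psi L\subset\phi L$, then $\phi^{-1}\psi\in M$. By induction on the index, $M$ is generated by the finite set $\Sigma=\{s\in M\mid pL\subset sL\}$.

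Put $\delta=\phi_{pL}$. The map $s\mapsto s^{-1}\delta$ is an injection of $\Sigma$ into itself, so it is a permutation. Its square is $s\mapsto\delta^{-1}s\delta$. Thus $\delta$ normalizes $M$, the union $\Gamma=\bigcup_j\delta^{-j}M$ is a group, and some power $\delta^n$ with $n>0$ is central in $\Gamma$.

Every lattice is moved into $L$ by a power of $\delta$, so $\Gamma$ is transitive on lattices. If $\delta^{-j}\phi L=L$ with $\phi\in M$ and $j\geq0$, then $\phi=\delta^j$. So the action is simply transitive.

The element $p^{-n}\delta^n$ fixes $L$ and commutes with $\Gamma$. It therefore fixes every lattice, so it is a scalar. The stabilizer in $\Gamma$ of the homothety class of $L$ is generated by $\delta$, so it has finite image in $PGL_m(\Q_p)$. The image of $\Gamma$ is thus discrete, and transitive on the vertices of the Bruhat-Tits building, which has dimension $m-1$. Mohammadi and Salehi Golsefidy \cite{msg} proved that over a local field of characteristic $0$, there is no discrete vertex-transitive subgroup when the building has dimension greater than $7$. Hence $m\leq 8$.
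\end{proof}

\Comment Compatible families such as $(\phi_{L'})$ appear in the work of Barthel and Stapleton \cite{bs} under the name of power sections. The argument with $\delta$ is Garside's argument for braid monoids. We do not address the converse of Theorem \ref{tbt}, and the theorem does not exclude norms for a single group. The difference from the elliptic case is that a quotient of $\widetilde G$ by an \'etale subgroup becomes a deformation of the original group only after a choice. A quotient of an elliptic curve is a point of $\MM$ without any choice.

\section{Appendix}\label{sapp}

We construct the functor $X\mapsto\Sp_X$ on $\Span$, following the construction of Bachmann and Hoyois \cite{bh} for finite groups. For a fixed compact Lie group, finite index norms are also treated in \cite{hjs}.

Let $\TT_X$ be the category of faithful maps to $X$, so that $\TT_{\B G}$ is the category of $G$-spaces. For a covering $f$, restriction has a right adjoint $f_*$, namely coinduction. It commutes with base change by the double coset formula. Unfurling \cite[Example 3.4]{hhln} makes $X\mapsto\TT_X$ a product-preserving functor on $\Span$. Each fixed point space of $f_*U$ is a finite product of fixed point spaces of $U$. So all the functors involved preserve sifted colimits, pullbacks and inclusions of summands.

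Let $\TT_{X,+}\subset\TT_{X,*}$ be the full subcategory of pointed objects of the form $U_+$. It is the category of spans in $\TT_X$ whose backward map is the inclusion of a summand. Hence it is also functorial on $\Span$.

The category $\TT_X$ is freely generated under sifted colimits by the finite unions of orbits $U$, and $\TT_{X,*}$ is freely generated by the corresponding $U_+$ \cite[Lemma 2.1]{bh}. Consequently, a functor on $\TT_{X,+}$ whose restriction to $\TT_X$ preserves sifted colimits is left Kan extended from these generators. It extends uniquely to a functor on $\TT_{X,*}$ preserving sifted colimits. This universal property makes $X\mapsto\TT_{X,*}$ a product-preserving functor on $\Span$. Since $\Span$ is semiadditive, it lifts to symmetric monoidal categories.

The derived indexed smash product has fixed points which are finite smash products of fixed points. It therefore preserves sifted colimits, and it extends $U_+\mapsto(f_*U)_+$. So it is the functor $f_\otimes$ just constructed. This proves \eqref{enorm} for pointed spaces. In particular, all spans preserve representation spheres.

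Finally, $\Sp_X$ is obtained from finite pointed complexes by inverting the representation spheres and taking the Ind-completion \cite[Appendix C]{gm}. Thus $\TT_{X,*}\to\Sp_X$ is initial among symmetric monoidal functors which preserve filtered colimits and invert these spheres. Here the targets are required to have filtered colimits compatible with the tensor product. This universal property gives the functor $X\mapsto\Sp_X$ on $\Span$, and extends \eqref{enorm} to spectra. On backward maps we recover the usual restriction and inflation, and on finite groupoids we recover the functor of \cite{bh}.

\end{document}
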